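\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{fingen}{Finite Generation Property}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\sD}{\mathsf D}
\newcommand{\sC}{\mathsf C}
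\newcommand{\fm}{\mathfrak m}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\AH}{AH}

\title[Crepant resolution correspondence for projective orbifolds]{Higher genus Gromov--Witten theory of projective orbifolds with isolated cyclic singularities:\\ crepant resolution correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Genlik and Tseng showed that, for special torus weights, a substitution of generators carries the Gromov--Witten potentials of $K\PP^{n-1}$ to those of $[\C^n/\Z_n]$. We prove a correspondence of this form for every projective Gorenstein orbifold with isolated cyclic singularities and each of its projective crepant resolutions, in all genera and all curve classes. No torus action or semisimplicity is assumed.

The substitution is an isomorphism between finitely generated rings of series. It is $p$-adic analytic continuation exactly when the $p$-th power map preserves ages. For these primes the two theories are continuations of each other with no quantized correction, although the hard Lefschetz condition fails in dimension at least three. Kummer congruences for orbifold invariants follow.
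\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the crepant resolution correspondence of Genlik and Tseng \cite{gt2} from the local geometry $[\C^n/\Z_n]$ to projective varieties.

\subsection{Basic set-up}\label{sec:setup}
Let $X$ be a complex projective variety of dimension $n\geq2$ with finitely many singular points. We assume that each is of the form $\C^n/G$, where $G\subset SL_n(\C)$ is cyclic and acts freely away from the origin. Let $\cX$ be the associated orbifold and let $Y\to X$ be a projective crepant resolution. The letter $\cZ$ stands for either $\cX$ or $Y$.

The exceptional divisors $E_b$ of $Y$ correspond to the twisted sectors of $\cX$ of age one \cite{ir}. Take one variable $x_b$ for each. Let $\Lambda_\cX$ be the monoid of non-negative integer vectors $(l_b)$. Let $\Lambda_Y$ be the monoid of integer vectors in the cone spanned by the vectors $(E_b\cdot C)_b$, where $C$ is an exceptional curve. Put
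$$\K_\cZ=\Q\ps{\Lambda_\cZ}[x^{\pm1}],$$
where $l\in\Lambda_\cZ$ is written as the monomial $x^l$.

In Section \ref{sec:I}, the $I$-functions of the singular points are used to define a mirror map $\tau^\cZ$ and classes $\bar\xi_k^\cZ$ in $H^*_{\mathrm{CR}}(\cZ)\otimes\K_\cZ$. The index $k$ runs over the same set for $\cX$ and for $Y$. These classes are supported over the singular points, and together with $H^*(X)$ they span $H^*_{\mathrm{CR}}(\cZ)\otimes\K_\cZ$. An \emph{insertion} is a pair $(\gamma^Y,\gamma^\cX)$ which is either $(\bar\xi_k^Y,\bar\xi_k^\cX)$ or the pair of pullbacks of a class in $H^*(X,\Q)$. For $\beta\in H_2(X,\Q)$ the potentials are
\begin{equation}\label{eq:pot}
\cF^\cZ_{g,\beta}(\gamma_1,\dots,\gamma_m)=\sum_{\tilde\beta\mapsto\beta}\ \sum_{l\geq0}\frac{x^{\tilde\beta}}{l!}
\left\langle\gamma_1^\cZ,\dots,\gamma_m^\cZ,\tau^\cZ,\dots,\tau^\cZ\right\rangle^\cZ_{g,m+l,\tilde\beta}.
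\end{equation}
Here $x^{\tilde\beta}=\prod_bx_b^{E_b\cdot\tilde\beta}$ for $Y$ and $x^{\tilde\beta}=1$ for $\cX$. We always assume that $\beta\neq0$ or $2g-2+m>0$.

For example, suppose that there is one singular point, of type $\frac1n(1,\dots,1)$. Then $\K_\cX=\Q(\!(x)\!)$, $\K_Y=\Q(\!(x^{-1})\!)$, and the variable $q$ of \cite{gt2} is $x^{-n}$. Up to a common power of $x$, the pairs $(K_cE^c,K_c\phi_c)$ with $1\leq c\leq n-1$ are insertions, where $K_c$ denotes on each side the series of that name in \cite{gt2}.

Let $p$ be a prime. For a series $F$, let $\|F\|_p$ be the supremum of the $p$-adic absolute values of its coefficients. We call $F\in\K_Y$ and $F'\in\K_\cX$ \emph{$p$-adic continuations} of each other, and write $F\sim_pF'$, if both have finite norm and for every $s$ there are $P_s,Q_s\in\Q_p[x^{\pm1}]$ with $\|Q_s\|_p=1$ and
\begin{equation}\label{eq:cont}
Q_sF\equiv P_s,\qquad Q_sF'\equiv P_s\pmod{p^s}.
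\end{equation}
Thus, modulo each power of $p$, the two series are expansions of one rational function. This is analytic continuation in the sense of Krasner and Dwork.

We call $p$ \emph{ordinary} if
$$\age(h^p)=\age(h)$$
for every element $h$ of every isotropy group $G$. A prime congruent to $1$ modulo all the orders $|G|$ is ordinary. An ordinary prime divides none of these orders.

\subsection{Results}
Bryan and Graber \cite{bg} predicted that the potentials of an orbifold and of a crepant resolution are analytic continuations of each other, provided that the hard Lefschetz condition $\age(h^{-1})=\age(h)$ holds. In our setting this condition fails when $n\geq3$. The general conjecture \cite{cit,cr} then corrects the continuation by a quantized symplectic transformation. It was proved in genus zero for toric wall-crossings in \cite{cij}. In all genera it was proved for compact weak Fano toric orbifolds in \cite{ci1}, for $[\C^3/\Z_3]$ in \cite{ci2}, and for toric Calabi--Yau $3$-orbifolds in \cite{flyz}.

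Lho and Pandharipande \cite{lp} found a formulation for $[\C^3/\Z_3]$ without quantization. The potentials are lifted to polynomial rings, and a substitution $\Upsilon$ of generators matches the lifts. Genlik and Tseng \cite{gt2} proved this for $[\C^n/\Z_n]$ and $K\PP^{n-1}$, with the torus weights specialized to roots of unity. All these higher genus results concern toric targets, whose theories are semisimple.

In Section \ref{sec:ring} we construct finitely generated $\Q$-algebras $\F_Y\subset\K_Y$ and $\F_\cX\subset\K_\cX$ and an isomorphism
$$\Upsilon:\F_Y\longrightarrow\F_\cX .$$
They depend only on the singular points of $X$ and on how these are resolved.

\begin{fingen}[= Theorem \ref{thm:main}]
For all $g$, $\beta$ and all insertions, $\cF^\cZ_{g,\beta}(\gamma_1,\dots,\gamma_m)\in\F_\cZ$.
\end{fingen}

\begin{mainthm}[= Theorems \ref{thm:Ups} and \ref{thm:main}]
For all $g$, $\beta$ and all insertions,
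$$\cF^\cX_{g,\beta}(\gamma_1,\dots,\gamma_m)=\Upsilon\left(\cF^Y_{g,\beta}(\gamma_1,\dots,\gamma_m)\right).$$
Moreover, $F\sim_p\Upsilon(F)$ holds for all $F\in\F_Y$ if and only if $p$ is ordinary. In particular, at every ordinary prime the potentials of $Y$ and $\cX$ are $p$-adic continuations of each other.
\end{mainthm}

The rings consist of actual series, so no lifts are chosen. The theorem of \cite{gt2} is a specialization of the local case, Theorem \ref{thm:local}; see Remark \ref{rem:gt}.

Gorenstein isolated quotient singularities of odd prime dimension are cyclic \cite{kn}. Hence the Main Theorem covers all projective Gorenstein threefolds with isolated quotient singularities. In any dimension $n\geq3$ it covers a general hypersurface of degree $nd$ in $\PP(1^n,n,n)$, which is Calabi--Yau for $d=3$ and of general type for $d>3$. We do not treat non-isolated or non-cyclic singularities.

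For points of type $\frac1n(1,\dots,1)$ with $n\geq3$ we prove two more statements. The potentials themselves are $p$-adic continuations if and only if $p\equiv1\bmod n$ (Corollary \ref{cor:sharp}). For these primes the invariants of $\cX$ satisfy Kummer congruences in the number of age one insertions (Corollary \ref{cor:kummer}).

The proof draws on several earlier ideas. Degeneration to a toric local model was used for flops in \cite{lr,illw}, and disc contributions were compared across crepant resolutions in \cite{bcr}. The description of $R$-matrices by oscillatory integrals is Givental's \cite{giv}, in the form given in \cite{ccit} and used in \cite{lp,gt2}. The $p$-adic argument uses Dwork's splitting function and contraction method \cite{dw,as} and Wan's Hasse polynomials \cite{wan}. It is close to the higher Hasse--Witt theory of Beukers and Vlasenko \cite{bv}. The guiding example is Katz's evaluation of the $p$-adic modular form $E_2$ at ordinary CM points \cite{katz}. Frobenius structures on genus zero quantum connections are studied in \cite{bps}.

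\subsection{Outline}
Section \ref{sec:local} recalls the equivariant theory of the two local models at a singular point. Section \ref{sec:ring} constructs the rings and $\Upsilon$. Section \ref{sec:comp} compares the local cohomological field theories, and then the contributions of curves which leave the local model. Section \ref{sec:global} proves the Main Theorem and its corollaries. Two proofs are postponed: the $R$-matrix identity to Section \ref{sec:osc}, and the $p$-adic analysis of the $I$-function to Appendix \ref{app}.

\subsection{Notation}
We write $\N=\Z_{\geq0}$ and $\theta_b=x_b\,\partial/\partial x_b$. The fractional part of $c$ is $\langle c\rangle$, and $\fm$ is the ideal of series in $\Q\ps\Lambda$ without constant term. The label $\cZ$ is often omitted.

Our matrices are indexed by a graded set with finitely many elements in each degree, and are divided into blocks by increasing degree. If the leading block minors of $Z$ are units, there is a unique \emph{Gauss decomposition}
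$$Z=[Z]_-[Z]_0[Z]_+$$
into block lower unitriangular, block diagonal and block upper unitriangular factors. Their entries are integer polynomials in the entries of $Z$ and the inverses of those minors. The factor $[Z]_+$ is the only block upper unitriangular $U$ for which $ZU^{-1}$ is block lower triangular.

\section{Gromov--Witten theory of the local models}\label{sec:local}

Until Section \ref{sec:deg} we fix a singular point and use only its variables $x_b$, unless stated otherwise.

\subsection{Toric data}
Diagonalize $G$ and put
$$N=\{k\in\Q^n:\exp(2\pi\sqrt{-1}\,k)\in G\},\qquad P=N\cap\Q_{\geq0}^n,\qquad P^\circ=N\cap\Q_{>0}^n .$$
The degree $|k|=\sum_jk_j$ is an integer. Since the action is free away from $0$,
\begin{equation}\label{eq:free}
\text{an element of $N$ with one integral coordinate lies in $\Z^n$.}
\end{equation}
So the set $A$ of degree one elements of $P$ consists of the standard basis $e_1,\dots,e_n$ and the set $A^\circ=A\cap P^\circ$, which indexes the variables $x_b$. We put $x_{e_j}=1$.

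The local model of $\cX$ is $V_\cX=[\C^n/G]$, whose fan is the positive orthant. The resolution is also toric in \'etale coordinates. Indeed, $X$ is $\Q$-factorial, so $Y$ is the blow-up of the ideal defined by a relatively ample exceptional divisor. This ideal is monomial, because the $E_b$ are the monomial valuations $b\in A^\circ$ \cite{ir}. We obtain a projective toric resolution $V_Y\to\C^n/G$ whose fan is unimodular, with rays generated by $A$. The torus $\mathrm T=(\C^*)^n$ acts on both models, with equivariant parameters $\lambda=(\lambda_1,\dots,\lambda_n)$. We call the fibre of $V_\cZ$ over the origin the \emph{core}.

We identify a cone with its set of generators. For $k\in P$ write $k=\sum_b\Psi_b(k)\,b$, where $\Psi(k)\in\Q_{\geq0}^A$ is supported on a cone, and put $\langle k\rangle=\sum_b\langle\Psi_b(k)\rangle b$. The elements $v=\langle k\rangle$ index the sectors of $V$, and $|v|$ is the age. For $Y$ the only sector is $v=0$. For $\cX$ the sectors form the set $N\cap[0,1)^n\cong G$.

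The ring $\sH=H^*_{\mathrm{T,CR}}(V,\Q)$ has a basis $\phi_k$, $k\in P$, where $\phi_k$ has complex degree $|k|$. The product $\phi_k\phi_{k'}$ is $\phi_{k+k'}$ if $k,k'$ lie in a common cone, and is zero otherwise \cite[Section 2.3]{ccit}. Put $D_b=\phi_b$ if $b$ generates a ray, and $D_b=0$ otherwise. Then $\lambda=\sum_bD_b\,b$. For a maximal cone $\sigma$, we write $\gamma|_{\sigma,v}$ for the restriction of $\gamma$ to the corresponding fixed point in the sector $v$.

The ideal $\sH^\circ$ spanned by the $\phi_k$ with $k\in P^\circ$ is the equivariant cohomology with support in the core. For $\gamma\in\sH^\circ$, let $\bar\gamma\in H^*_{\mathrm{CR}}(\cZ)$ be its non-equivariant limit, extended by zero.

We shall often use the following fact. It is clear for $\cX$, and for $Y$ it is the description of the Mori cone in \cite[Section 2.5]{ccit}.
\begin{equation}\label{eq:mori}
\parbox{0.82\textwidth}{If $\sum_bl_b\,b=0$ and $l_b\geq0$ for all $b$ outside some cone, then $(l_b)_{b\in A^\circ}$ lies in the cone spanned by $\Lambda$, and it vanishes only if $l=0$.}
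\end{equation}

\subsection{The $I$-function}\label{sec:I}
Let $f=\sum_{b\in A}x_bw^b$ and $\mathcal B=\bigoplus_{k\in P}\K[z]\,w^k$, graded by $\deg w^k=|k|$ and $\deg z=1$. On $\mathcal B$ we have operators
$$\lambda_j=z\,w_j\partial_{w_j}+w_j\partial_{w_j}f,\qquad \nabla_b=z\theta_b+x_bw^b\quad(b\in A^\circ).$$
At $z=0$ the first formula makes the monoid ring $\K[P]$ an algebra over $\K[\lambda]$. Let $\Delta$ be the determinant, in a basis of $N$, of the Hessian $\sum_bx_bw^b\,b\otimes b$.

Define a $\K[z]$-linear map on $\mathcal B$ by
\begin{equation}\label{eq:I}
\sI(w^k)=\sum_lx^l\prod_{b\in A}\frac{\prod_{c\leq0,\ c\in l_b+\Z}(D_b+cz)}{\prod_{c\leq l_b,\ c\in l_b+\Z}(D_b+cz)}\ \phi_{v(l)},\qquad v(l)=\sum_b\langle-l_b\rangle b.
\end{equation}
The sum is over $l\in\Q^A$ such that $\sum_bl_b\,b=-k$ and $\{b:l_b\notin\N\}$ is a cone. The series is homogeneous of degree $|k|$. By \eqref{eq:mori}, $x^{\Psi(k)}\sI(w^k)$ is a power series supported on $\Lambda$. Its constant term is
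\begin{equation}\label{eq:nu}
\nu_k(z)=\phi_{\langle k\rangle}\prod_b\ \prod_{0\leq i<\lfloor\Psi_b(k)\rfloor}\bigl(D_b-(\langle\Psi_b(k)\rangle+i)z\bigr),\qquad \nu_k(0)=\phi_k .
\end{equation}

Fix a maximal cone $\sigma$ and a sector $v$, and put $y_b=D_b|_\sigma/z-\Psi_b(v)$. The substitution $u=l+D|_\sigma/z$ gives
\begin{equation}\label{eq:gamma}
x^{D|_\sigma/z}\ \sI(w^k)\big|_{\sigma,v}=z^{|k|-|v|}\prod_{b\in\sigma}\Gamma(y_b+1)\ \sum_u\frac{x^u}{\prod_{b\in A}\Gamma(u_b+1)}.
\end{equation}
Here $\sum_bu_b\,b=\lambda/z-k$, with $u_b\in\N$ for $b\notin\sigma$ and $u_b\in y_b+\Z$ for $b\in\sigma$.

Suppose that $k\in P^\circ$, or that $k=0$ and $l\neq0$. Then the cone $\{b:l_b\notin\N\}$ lies in no coordinate hyperplane, as one sees from the corresponding coordinate of $\sum l_b\,b=-k$. So this term of \eqref{eq:I} lies in $\sH^\circ$. In particular
$$\sI(1)=1+\tau/z+O(z^{-2}),\qquad \tau\in\bigoplus_{b\in A^\circ}\fm\,\phi_b .$$
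The class $\tau^\cZ$ in \eqref{eq:pot} is the sum of the classes $\bar\tau$ over the singular points.

Let $\langle\!\langle\cdots\rangle\!\rangle_g$ be the equivariant correlators of $V$, summed over degrees and over insertions of $\tau$ as in \eqref{eq:pot}. Let $\Omega_{g,m}$ be the corresponding classes on $\overline M_{g,m}$ and let $\star$ be the quantum product. Define the fundamental solution $M(z)$ by
$$(\phi,M(z)\gamma)=(\phi,\gamma)+\Big\langle\!\!\Big\langle\frac{\phi}{z-\psi},\gamma\Big\rangle\!\!\Big\rangle_0 .$$
We use the following form of the toric mirror theorem.

\begin{thm}[{\cite[Theorems 1.1, 1.2 and Section 4]{ccit}}]\label{thm:mirror}
There is a graded $\K[\lambda,z]$-linear isomorphism $\Theta:\mathcal B\to\sH\otimes\K[z]$ such that
$$\sI=M\circ\Theta,\qquad \Theta\circ\nabla_b=\bigl(z\theta_b+(D_b+\theta_b\tau)\star\bigr)\circ\Theta .$$
Its reduction $\xi=\Theta|_{z=0}$ is a ring isomorphism from $\K[P]$ to quantum cohomology, and $(\xi(g),\xi(g'))=\operatorname{Tr}(gg'/\Delta)$, the trace being taken over the fraction field of $\K[\lambda]$.
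\end{thm}

Put $\xi_k=\xi(w^k)$. Then $\xi_0=1$, $x_b\xi_b=D_b+\theta_b\tau$ for $b\in A^\circ$, and $\xi_k\star\xi_{k'}=\xi_{k+k'}$.

Now set $z=1$ and view $\sI$ as a $P\times P$ matrix whose $k$-th column is $\sI(w^k)$. Since $M=\mathrm{Id}+O(z^{-1})$ and $\Theta$ is polynomial in $z$, homogeneity shows that $M=[\sI]_-$ and $\Theta=[\sI]_0[\sI]_+$. The columns of $[\sI]_0$ are the $\xi_k$. We define
\begin{equation}\label{eq:U}
U=U^\cZ=[\sI]_+,\qquad s_k=\Theta^{-1}(\xi_k)=\sum_{k'}(U^{-1})_{k'k}\,z^{|k|-|k'|}w^{k'}.
\end{equation}
The matrix $\sI$ preserves the graded subspace indexed by $P^\circ$, hence so do its Gauss factors. Therefore the $\xi_k$ with $k\in P^\circ$ form a basis of $\sH^\circ\otimes\K$. They give the insertions $\bar\xi_k$ of Section \ref{sec:setup}.

\subsection{The $R$-matrix}
Over $\overline{\Q(\lambda)}\ps\Lambda$ the product $\star$ is semisimple. Let $\tilde\epsilon_\alpha$ be the normalized idempotents, and let $\mu_{b\alpha}$ be the eigenvalue of $(D_b+\theta_b\tau)\star$ on $\tilde\epsilon_\alpha$. By the Givental--Teleman theorem \cite{giv,tel}, $\Omega$ is obtained from its topological part by the unit-preserving action \cite{ppz} of a symplectic matrix $R(z)$. The vectors $y=R\tilde\epsilon_\alpha$ satisfy
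\begin{equation}\label{eq:flat}
(z\theta_b+\mu_{b\alpha})\,y=(D_b+\theta_b\tau)\star y .
\end{equation}
By orbifold quantum Riemann--Roch \cite{tseng}, the reduction of $R$ modulo $\fm$ multiplies $\gamma|_{\sigma,v}$ by
\begin{equation}\label{eq:qrr}
\exp\Bigl(\sum_{b\in\sigma}\sum_{j\geq1}\frac{B_{j+1}(\Psi_b(v))}{j(j+1)}\Bigl(\frac{-z}{D_b|_\sigma}\Bigr)^j\Bigr),
\end{equation}
where the $B_j$ are the Bernoulli polynomials. See \cite[Sections 5 and 6]{zong} for this combination of the two theorems.

For $g\in\mathcal B$ define the stationary phase expansion
$$\mathsf A(g)=\exp\Bigl(-\frac z2\sum_{i,j}\mathsf h^{ij}\partial_{t_i}\partial_{t_j}\Bigr)\Bigl(g(we^t)\,e^{f_{\geq3}(t)/z}\Bigr)\Big|_{t=0}.$$
Here $(\mathsf h^{ij})$ is the inverse of the matrix $(\sum_bx_bw^bb_ib_j)$, and $f_{\geq3}$ is the part of order at least three in the Taylor series of $f(we^t)$. The series $\mathsf A(w^k)$ lies in $\Q[x][P][\Delta^{-1}]\ps z$ and is the same for $\cX$ and $Y$.

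\begin{lem}\label{lem:R}
For all $g\in\mathcal B$ we have $R(-z)^{-1}\Theta(g)=\xi(\mathsf A(g))$.
\end{lem}

This is essentially \cite[Proposition 6.9]{ccit}. A proof is given in Section \ref{sec:osc}.

\section{Rings of functions}\label{sec:ring}

\subsection{Preparations}
Let $\delta\in\Z[x]$ be the principal $A$-determinant of $f$. It is non-zero exactly where the functions $w_j\partial_{w_j}f$ have no common zero on $\operatorname{Proj}\C[P]$. By \cite[Chapter 10, Theorem 1.4]{gkz}, $\delta$ is a monomial times an element of $\Z[\Lambda_\cZ]$ whose constant term is $\pm1$ for $Y$ and $\pm|G|^{|G|}$ for $\cX$. So both rings $\K_\cZ$ are algebras over
$$\cO=\Q[x^{\pm1},\delta^{-1}].$$
Let $\cN\subset\cO[\lambda]$ be the multiplicative set of polynomials which remain non-zero at every closed point of $\operatorname{Spec}\cO$. It contains all non-zero elements of $\Q[\lambda]$.

\begin{lem}\label{lem:alg}
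\begin{enumerate}
\item The $\cO[\lambda]$-module $\cO[P]$ is locally free, and is generated by the $w^k$ with $|k|\leq n-1$.
\item The localization $J=\cO[P]_\cN$ is finite \'etale over $\cO[\lambda]_\cN$, and $\Delta$ is a unit in $J$.
\item If $S\subset B$ are $\cO$-algebras, then $B[\lambda]$ embeds in $B[\lambda]_\cN$ and $S[\lambda]_\cN\cap B[\lambda]=S[\lambda]$.
\end{enumerate}
\end{lem}

\begin{proof}
At each closed point of $\operatorname{Spec}\cO$, the $\lambda_j$ form a system of parameters of $\C[P]$. This ring is Cohen--Macaulay, with Hilbert series $\sum_{h\in G}t^{\age(h)}/(1-t)^n$. So its quotient by the $\lambda_j$ vanishes in degrees at least $n$. Nakayama's lemma gives the generators. A finite Cohen--Macaulay module of full dimension over a regular ring is locally free. This proves (1).

On the torus, $\Delta$ is a non-zero multiple of the logarithmic Jacobian of the finite map $\lambda$, so it is non-zero at each closed point of $\operatorname{Spec}\cO$. Its norm therefore lies in $\cN$. Also $\Delta$ vanishes on the toric boundary, where the Hessian drops rank. This proves (2).

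Multiplication by an element of $\cN$, on polynomials of bounded degree, is a map of finite free $\cO$-modules which is injective at each closed point. Hence it has an $\cO$-linear left inverse. Tensoring with $B$ and with $B/S$ gives (3).
\end{proof}

\subsection{Descriptions of the rings}
Let
$$\bS\subset\K_Y\times\K_\cX$$
be the $\cO$-subalgebra generated by the pairs $(U^Y_{k'k},U^\cX_{k'k})$. When all singular points are considered together, $\bS$ denotes the ring generated by these subalgebras. We define $\F_Y$ and $\F_\cX$ to be the two projections of $\bS$.

\begin{lem}
The pairs with $|k'|<|k|\leq n-1$ generate $\bS$ over $\cO$. In particular $\F_Y$ and $\F_\cX$ are finitely generated.
\end{lem}

\begin{proof}
The map $w^k\mapsto s_k$ is $\Theta^{-1}\circ\xi$, so it is $\K[\lambda]$-linear. By Lemma \ref{lem:alg}(1), every $s_k$ is a combination of those of degree at most $n-1$, with coefficients in $\cO[\lambda]$ which do not depend on $\cZ$. Now use \eqref{eq:U} and the fact that $U$ is unitriangular.
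\end{proof}

The norm $\|\cdot\|_p$ is multiplicative on series of finite norm, because $\F_p\ps\Lambda$ is a domain. So \eqref{eq:cont} gives
\begin{equation}\label{eq:isom}
F\sim_pF'\quad\Longrightarrow\quad\|F\|_p=\|F'\|_p .
\end{equation}
The pairs with $F\sim_pF'$ form a $\Q[x^{\pm1}]$-algebra. It is closed under $\theta_b$, since $Q^2\theta_bF=Q\,\theta_b(QF)-(\theta_bQ)\,QF$. The next statement is proved in Appendix \ref{app}.

\begin{prop}\label{prop:padic}
For every prime $p$ the entries of $U^Y$ have $p$-integral coefficients. We have $U^Y_{k'k}\sim_pU^\cX_{k'k}$ for all $k',k$ if and only if $\age(h^p)=\age(h)$ for all $h\in G$.
\end{prop}

\begin{thm}\label{thm:Ups}
The ring $\bS$ is the graph of an isomorphism $\Upsilon:\F_Y\to\F_\cX$. We have $F\sim_p\Upsilon(F)$ for all $F\in\F_Y$ if and only if $p$ is ordinary.
\end{thm}

\begin{proof}
Let $p$ be ordinary. Then $p\nmid|G|$, so the two expansions of $\delta^{-1}$ are $p$-adic continuations. By Proposition \ref{prop:padic}, every pair in $\bS$ satisfies $F\sim_pF'$. Ordinary primes exist, so \eqref{eq:isom} shows that both projections of $\bS$ are injective. The converse in the second assertion is part of Proposition \ref{prop:padic}.
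\end{proof}

\section{Comparison of cohomological field theories}\label{sec:comp}

A quantity defined for both $Y$ and $\cX$ will be called \emph{matched} if the pair of its two values lies in $\bS[\lambda]_\cN$. A cohomology class on $V$ is \emph{matched} if its two values are the images under $\xi$ of an element of $J\otimes_\cO\bS$.

\subsection{Gromov--Witten classes}

\begin{thm}\label{thm:local}
For $2g-2+m>0$ and $k_1,\dots,k_m\in P$, the class
$$\lambda_1\cdots\lambda_n\ \Omega_{g,m}(\xi_{k_1},\dots,\xi_{k_m})$$
of $V_\cZ$ lies in $H^*(\overline M_{g,m},\Q)\otimes\F_\cZ[\lambda]$, and $\Upsilon$ carries the class of $V_Y$ to that of $V_\cX$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:alg}(2), $J\otimes_\cO\bS$ is a Frobenius algebra over $\bS[\lambda]_\cN$, with the perfect pairing $\operatorname{Tr}(gg'/\Delta)$. By Theorem \ref{thm:mirror}, its two projections give the two quantum cohomology algebras. By \eqref{eq:U}, the rule $w^k\mapsto\mathsf A(s_k)$ defines a power series of endomorphisms of $J\otimes_\cO\bS$. By Lemma \ref{lem:R}, its projections are the two matrices $R(-z)^{-1}$.

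The Givental--Teleman formula is a finite sum of rational tautological classes, whose coefficients are contractions of the unit, the product, the pairing, its inverse and the coefficients of $R^{-1}$. So the coefficients of $\Omega_{g,m}(\xi_{k_1},\dots,\xi_{k_m})$ are matched.

It remains to remove denominators. For $m\geq1$ the map $\mathrm{ev}_1$ is proper, and $\lambda_1\cdots\lambda_n\in\sH^\circ$ has compact support. So the class in the statement is polynomial in $\lambda$, of bounded degree by homogeneity. The dilaton equation gives the same for $m=0$. Apply Lemma \ref{lem:alg}(3) to $\bS\subset\K_Y\times\K_\cX$.
\end{proof}

\begin{rem}\label{rem:gt}
Let $G$ be of type $\frac1n(1,\dots,1)$, so that $A^\circ=\{b\}$, and use the notation of \cite{gt2}. Our weights are $\lambda_i=-\chi_i$. When the $\chi_i$ are the $n$-th roots of unity, $x^c\xi_{cb}$ equals $(-n)^cK_cH^c$ on $K\PP^{n-1}$ and $K_c\phi_c$ on $[\C^n/\Z_n]$, for $0\leq c\leq n-1$. The orbifold weights of \cite{gt2} are, up to order, $\rho^{-1}\lambda_i$ with $\rho^n=-1$. The potential with insertions $\phi_{c_1},\dots,\phi_{c_m}$ has degree $\sum c_i-(n-3)(1-g)-m$ in the weights. So the change of weights multiplies it by
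$$(-1)^{1-g}\rho^{3g-3+m}\rho^{-\sum c_i}.$$
The last factor is absorbed by the rule $C_i\mapsto-\frac\rho nC_i$ of \cite{gt2}, and Theorem \ref{thm:local} becomes the identity of their Main Theorem.
\end{rem}

\subsection{Legs}
Compactify $V_\cX$ to $\overline V_\cX=[\PP^n/G]$, with divisor at infinity $D_\infty=[\PP^{n-1}/G]$. Replacing $V_\cX$ by $V_Y$ gives a compactification $\overline V_Y$. The two spaces agree away from their cores.

The only $\mathrm T$-invariant curves contained in neither the core nor $D_\infty$ are the proper transforms of the $n$ coordinate axes. We call them \emph{legs}. They have trivial generic stabilizer. The $j$-th leg meets the core at the fixed point of a cone
$$\sigma=\{e_i:i\neq j\}\cup\{b^*\},$$
where $b^*=e_j$ for $\cX$, and $b^*\in A^\circ$ has $j$-th coordinate $1/|G|$ for $Y$.

Let $e=(j,d)$ denote the $\mathrm T$-fixed cover $C$ of degree $d$ of the $j$-th leg. At the end which maps to the core, the coarse curve has tangent weight
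$$z_e=|G|\lambda_j/d .$$
This end lies in the sector $v$ with $v_j=\langle d/|G|\rangle$ for $\cX$, and in $v=0$ for $Y$. Let $\phi^e$ be the localized class with $(\phi^e,\gamma)=\gamma|_{\sigma,v}$ for all $\gamma$. The edge term of virtual localization, weighted by its degree, is
$$\mathsf w_e=\frac{x^{[C]}}{d\cdot e_{\mathrm T}\bigl(R\Gamma(C,T_{\overline V}(-\log D_\infty))^{\mathrm{mov}}\bigr)}.$$

\begin{lem}\label{lem:leg}
The expression $\mathsf w_e\cdot\sI(w^k)|_{\sigma,v,\,z=z_e}$ is a polynomial in $x$ over $\Q(\lambda)$, and it is the same for $Y$ and $\cX$.
\end{lem}

\begin{proof}
Put $z=z_e$ and use the notation of \eqref{eq:gamma}. Then $x^{[C]}=x^{D|_\sigma/z}$. The number $y_{b^*}$ equals $d$ for $Y$ and $\lfloor d/|G|\rfloor$ for $\cX$.

On $C$ the logarithmic tangent bundle is a sum of line bundles indexed by $b\in\sigma$. Near the core, the sections of the $b$-th summand have weights $y_bz,(y_b-1)z,\dots$. For $b^*$ the global sections have weights $y_{b^*}z,\dots,z,0$, so the moving part has Euler class $z^{y_{b^*}}\Gamma(y_{b^*}+1)$. For $b\neq b^*$, let $y'_bz$ be the weight of a generating section at the other end of $C$. Then the Euler class of $R\Gamma$ is
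$$z^{y_b-y_b'+1}\,\Gamma(y_b+1)/\Gamma(y'_b),$$
and $y_b'$ depends only on a neighbourhood of $D_\infty$. Since every $b\in A$ has degree one, $\sum_{b\in\sigma}y_b=\sum_i\lambda_i/z-|v|$. Hence
$$\mathsf w_e=\varepsilon_e\;x^{D|_\sigma/z}\,z^{|v|}\prod_{b\in\sigma}\Gamma(y_b+1)^{-1},$$
with a factor $\varepsilon_e$ independent of $\cZ$. By \eqref{eq:gamma}, the expression in the lemma is
$$\varepsilon_e\,z^{|k|}\sum_u\frac{x^u}{\prod_b\Gamma(u_b+1)}.$$

Terms with $u_{b^*}<0$ vanish. So we sum over solutions of $\sum u_b\,b=\lambda/z-k$ with $u_b\in\N$ for all $b\in A^\circ\cup\{e_j\}$. The remaining conditions $u_{e_i}\in y_{e_i}+\Z$, $i\neq j$, are automatic. Indeed $\sum_b(u_b-y_b)b=v-k$, so $\sum_{i\neq j}(u_{e_i}-y_{e_i})e_i$ lies in $N$, and \eqref{eq:free} applies. Thus the range of summation does not depend on $\cZ$. It is finite, because $\sum_bu_bb_j=d/|G|-k_j$.
\end{proof}

\subsection{Vertices}
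For covers $e^{(1)},\dots,e^{(r)}$ of legs and $k_1,\dots,k_m\in P$, define the \emph{vertex series}
\begin{equation}\label{eq:vertex}
\Big\langle\!\!\Big\langle\xi_{k_1},\dots,\xi_{k_m},\frac{\mathsf w_{e^{(1)}}\phi^{e^{(1)}}}{z_{e^{(1)}}-\psi},\dots,\frac{\mathsf w_{e^{(r)}}\phi^{e^{(r)}}}{z_{e^{(r)}}-\psi}\Big\rangle\!\!\Big\rangle_g .
\end{equation}
It is computed by localization on $V$. The denominators are invertible, since the weights of the compact invariant curves through $\sigma$ are not proportional to $z_e$. We include the usual unstable terms of degree zero:
$$\Big\langle\frac\phi{z-\psi}\Big\rangle=z(\phi,1),\qquad\Big\langle\frac\phi{z-\psi},\gamma\Big\rangle=(\phi,\gamma),\qquad\Big\langle\frac\phi{z-\psi},\frac{\phi'}{z'-\psi}\Big\rangle=\frac{(\phi,\phi')}{z+z'}.$$

\begin{lem}\label{lem:vertex}
If $r\geq1$ or $2g-2+m>0$, the series \eqref{eq:vertex} is matched.
\end{lem}

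\begin{proof}
Put $\zeta_e=\mathsf w_e\,M(z_e)^*\phi^e$. By Theorem \ref{thm:mirror},
$$(\zeta_e,\xi_k)=\mathsf w_e\cdot\sI(s_k)\big|_{\sigma,v,\,z=z_e}.$$
This is matched, by \eqref{eq:U} and Lemma \ref{lem:leg}. The pairing on $J$ is perfect, so the class $\zeta_e$ is matched.

Suppose that $2g-2+m+r>0$. The descendant--ancestor relation \cite[Appendix 2]{cg}, \cite[Section 5]{zong} turns \eqref{eq:vertex} into
$$\int_{\overline M_{g,m+r}}\frac{\Omega_{g,m+r}(\xi_{k_1},\dots,\xi_{k_m},\zeta_{e^{(1)}},\dots,\zeta_{e^{(r)}})}{\prod_i(z_{e^{(i)}}-\psi_{m+i})}.$$
For each power of $x$ that relation is an identity of rational functions of the variables $z$, so it may be evaluated at the $z_e$. The integral is matched by Theorem \ref{thm:local}.

Otherwise $g=0$ and $(m,r)$ is $(0,1)$, $(1,1)$ or $(0,2)$. By the string and WDVV equations the series is then
$$z_e(\zeta_e,1),\qquad(\zeta_e,\xi_k),\qquad\text{or}\qquad\frac{(\zeta_e,\zeta_{e'})}{z_e+z_{e'}}.$$
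Each of these is matched.
\end{proof}

\section{Crepant resolution correspondence}\label{sec:global}

\subsection{Relative invariants}
Fix a genus $g$, elements $k_1,\dots,k_m\in P^\circ\cup\{0\}$, and relative conditions $\eta$ along $D_\infty$. Thus $\eta$ is a list of contact orders weighted by classes in $H^*_{\mathrm{CR}}(D_\infty,\Q)$. Assume that $\eta\neq\emptyset$ or $2g-2+m>0$. Let $\mathcal G^\cZ$ be the series formed as in \eqref{eq:pot} from the connected non-equivariant relative invariants of $(\overline V_\cZ,D_\infty)$, with insertions $\bar\xi_{k_i}$ and conditions $\eta$, summed over all curve classes. Here $\bar\xi_0=1$.

\begin{prop}\label{prop:rel}
We have $(\mathcal G^Y,\mathcal G^\cX)\in\bS$.
\end{prop}

\begin{proof}
Lift the classes in $\eta$ to equivariant classes, in the same way for $Y$ and $\cX$. Lift $\bar\xi_k$ and $\bar\tau$ by $\xi_k$ and $\tau$. Apart from $\xi_0=1$, these lifts are supported on the core. We apply relative virtual localization \cite{gv}, with orbifold nodes treated as in \cite{liu}.

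A $\mathrm T$-fixed relative map consists of connected pieces mapping to the core, covers of legs, and possibly a map to the rubber over $D_\infty$. A piece mapping to the core may be a single point. We record this decomposition by a graph, but we do not record the degrees of the pieces in the core or the markings which carry $\tau$. All such markings lie on pieces in the core. The normal bundle of $D_\infty$ is ample, so $\eta$ bounds the degrees of the covers and of the rubber map. Hence there are finitely many graphs, and they are the same for $Y$ and $\cX$.

The contribution of a graph has the following factors.
\begin{enumerate}
\item There is a symmetry factor and a contribution of $D_\infty$. The latter is a rubber integral, or a product of restrictions of the classes in $\eta$ if there is no rubber. These factors lie in $\Q(\lambda)$ and depend only on the graph and on a neighbourhood of $D_\infty$.
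\item Each cover $e$ contributes $\mathsf w_e$.
\item Each piece in the core contributes a sum over fixed loci of stable maps to $V$. A cover $e$ attached to it contributes a node factor. This is the product of the order of the isotropy group at $\sigma$, the Euler class of the $v$-invariant part of the tangent space there, and $1/(z_e-\psi)$. It is exactly the insertion $\phi^e/(z_e-\psi)$.
\end{enumerate}
The factors (2) and (3) combine into a product of vertex series \eqref{eq:vertex}. The pieces which are points give the unstable terms. If a piece meets no cover, then it is the whole curve, so $\eta=\emptyset$ and $2g-2+m>0$. Lemma \ref{lem:vertex} therefore shows that the equivariant series is matched.

The relative moduli spaces are proper, and by crepancy the degree of the series in $\lambda$ is determined by $g$, $\eta$ and the $k_i$. So the equivariant series lies in $\K_\cZ[\lambda]$. By Lemma \ref{lem:alg}(3), the pair of series lies in $\bS[\lambda]$. Now set $\lambda=0$.
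\end{proof}

\subsection{Degeneration}\label{sec:deg}
We now consider all singular points together.

\begin{thm}[Crepant Resolution Correspondence]\label{thm:main}
For all $g$, $\beta$ and all insertions, $\cF^\cZ_{g,\beta}(\gamma_1,\dots,\gamma_m)$ lies in $\F_\cZ$, and
$$\cF^\cX_{g,\beta}(\gamma_1,\dots,\gamma_m)=\Upsilon\left(\cF^Y_{g,\beta}(\gamma_1,\dots,\gamma_m)\right).$$
\end{thm}

\begin{proof}
Let $\mathcal W_\cX$ be the blow-up of $\cX\times\mathbb A^1$ along the substacks $BG\times\{0\}$. Its special fibre is the union of the blow-up $\widetilde\cX$ of $\cX$ and one copy of $\overline V_\cX$ for each singular point, glued along the divisors $D_\infty$.

Let $u_1,\dots,u_n$ be the \'etale coordinates at a singular point and let $t$ be the coordinate on $\mathbb A^1$. Near the proper transform of $BG\times\mathbb A^1$, the functions $u_j/t$ and $t$ identify $\mathcal W_\cX$ \'etale locally with $V_\cX\times\mathbb A^1$. Replace this by $V_Y\times\mathbb A^1$. In other words, pass to the coarse space there and blow up the monomial ideal which defines $V_Y$. Monomial ideals are invariant under scaling by $t$, so the resulting family $\mathcal W_Y$ has fibre $Y$ for $t\neq0$. Its special fibre is the union of the same stack $\widetilde\cX$ with the spaces $\overline V_Y$.

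Both families map to $X$. A class from $X$ restricts to the same class on $\widetilde\cX$ in both, and to a multiple of $1$ on each $\overline V_\cZ$. The cores form trivial families disjoint from $\widetilde\cX$. So the classes $E_b$, $\bar\xi_k$ and $\tau^\cZ$ extend over $\mathcal W_\cZ$. The extensions vanish on $\widetilde\cX$ and restrict to the classes of the same name on $\overline V_\cZ$. In particular, the class $\beta$ and the weight $x^{\tilde\beta}$ are defined on the whole family.

Apply the degeneration formula \cite{li,af}. It writes $\cF^\cZ_{g,\beta}$ as a sum over splittings. Each term is the product of a rational number, some relative invariants of $\widetilde\cX$, and some series $\mathcal G^\cZ$. The first two factors do not depend on $\cZ$. The sum is finite: $\widetilde\cX$ has only finitely many effective classes over $\beta$ which meet each $D_\infty$ non-negatively, and these bound the relative conditions. A series $\mathcal G^\cZ$ with $\eta=\emptyset$ occurs only when the whole curve maps to $\overline V_\cZ$. In that case $\beta=0$, and so $2g-2+m>0$.

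Proposition \ref{prop:rel} now gives $(\cF^Y_{g,\beta},\cF^\cX_{g,\beta})\in\bS$, and Theorem \ref{thm:Ups} completes the proof.
\end{proof}

\subsection{Singularities of type $\frac1n(1,\dots,1)$}
Assume that $n\geq3$ and that $X$ is singular, with all singular points of type $\frac1n(1,\dots,1)$. The ordinary primes are then those congruent to $1$ modulo $n$. Fix a singular point. Let $x$ be its variable, $E$ its exceptional divisor and $\phi_1$ its age one class. Put $\theta=x\,\partial/\partial x$ and $\omega_c=x^c\bar\xi_{cb}$. From \eqref{eq:I},
$$\omega_1^\cX=(x+O(x^2))\,\phi_1,\qquad\omega_1^Y=C\cdot E,\qquad C=\sum_{d\geq0}a_d(-x)^{-nd},\quad a_d=\frac{(nd)!}{(d!)^n}.$$
For a prime $p$, let $r=\lfloor(p-1)/n\rfloor$ and $\mathsf h_p=\sum_{d\leq r}a_d(-x)^{-nd}$. Lucas's theorem gives $a_{d+pd'}\equiv a_da_{d'}\bmod p$ for $0\leq d<p$. Also $p\mid a_d$ for $r<d<p$. Hence
\begin{equation}\label{eq:lucas}
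\mathsf h_p\,C^{p-1}\equiv1\pmod p .
\end{equation}

\begin{cor}\label{cor:sharp}
All the potentials of $Y$ and $\cX$ are $p$-adic continuations of each other if and only if $p\equiv1\bmod n$.
\end{cor}

\begin{proof}
Sufficiency is part of the Main Theorem. For necessity take $g=0$ and $\beta=0$. The potentials below are local and of degree zero in $\lambda$, so they can be computed with the special weights of \cite{gt1,gt2}. On either side, those papers give series $C_1,\dots,C_n$ with $C_n=C_1$, for which $\omega_1$ is $C_1$ times a constant class. Quantum multiplication by that class has structure constants $C_{c+1}/C_1$, and $C_1\cdots C_n$ is a constant multiple of $F=x^n/\bigl(n(1-(-x/n)^n)\bigr)$. For $1\leq c\leq n-2$ their three-point formulas give
$$\cF_{0,0}(\omega_1,\omega_c,\omega_{n-1-c})=F,\qquad\cF_{0,0}(\omega_1,\omega_1,\omega_c,\omega_{n-1-c})=F\cdot\theta\log\frac{C_{c+1}}{C_1}.$$
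Now $1/F$ is a Laurent polynomial, and
$$n\,\theta\log C_1=\frac{\theta F}F-\sum_{c=1}^{n-2}\theta\log\frac{C_{c+1}}{C_1}.$$
So if the potentials are $p$-adic continuations, then so are the two series $\theta\log C_1$.

On $Y$ we have $C_1=C$, and \eqref{eq:lucas} gives $\mathsf h_p\,\theta\log C_1\equiv\theta\mathsf h_p\bmod p$. By \eqref{eq:isom} this also holds on $\cX$, where $\theta\log C_1=1+O(x)$. Since $a_r$ is a unit, the coefficients of $x^{-nr}$ give $1\equiv-nr\bmod p$. As $1\leq nr+1\leq p$, we get $p=nr+1$.
\end{proof}

\begin{cor}\label{cor:kummer}
Fix $g$, $\beta$ and $\gamma_1,\dots,\gamma_m\in H^*(X,\Q)$, and put
$$N_k=\langle\gamma_1,\dots,\gamma_m,\phi_1,\dots,\phi_1\rangle^\cX_{g,m+k,\beta}.$$
Let $k_0\geq0$ be least such that $\beta\neq0$ or $2g-2+m+k_0>0$. For each prime $p=nr+1$ there is an integer $\kappa\geq0$, zero for all but finitely many $p$, such that
$$N_{k+(p-1)p^{s-1}}\equiv\bigl(-(r!)^n\bigr)^{p^{s-1}}N_k\pmod{p^{s-\kappa}}\qquad\text{for all }s\geq1,\ k\geq k_0+s .$$
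\end{cor}

\begin{proof}
Let $F_k$ be the potential with insertions $\gamma_1,\dots,\gamma_m$ and $k$ copies of $\omega_1$. The generators of $\F_Y$ are integral at every prime, so $F^Y_{k_0}$ has bounded denominators. Let $\kappa\geq0$ be least with $\|F^Y_{k_0}\|_p\leq p^\kappa$.

The flat coordinate along $E$ is $t=\log x-\frac1n\sum_{d\geq1}a_d(-x)^{-nd}/d$. We have $a_{pd}\equiv a_d\bmod pd\,\Z_p$, since $(\sum y_i)^{npd}\equiv(\sum y_i^p)^{nd}$ to this modulus. By Dwork's lemma, $e^t\in x(1+x^{-1}\Z_p\ps{x^{-1}})$. The divisor equation therefore gives
$$F_k^Y=C^k\sum_{j\in\Z}c_j\,j^{k-k_0}e^{jt},$$
where the $c_j$ are series in the other variables, of norm at most $p^\kappa$.

Put $e=(p-1)p^{s-1}$. Euler's congruence and \eqref{eq:lucas} give
$$\mathsf h_p^{p^{s-1}}F_{k+e}\equiv F_k\pmod{p^{s-\kappa}}$$
on $Y$ for $k\geq k_0+s$. By the Main Theorem and \eqref{eq:isom}, this congruence and the bound $\|F_k\|_p\leq p^\kappa$ also hold on $\cX$. There, with the other variables set to zero, $F_k=N_kx^k+O(x^{k+1})$. The coefficient of $x^k$ gives $a_r^{p^{s-1}}N_{k+e}\equiv N_k$. Finally $a_r\equiv-(r!)^{-n}\bmod p$ by Wilson's theorem.
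\end{proof}

\begin{rem}
For $n=3$, $g=0$, $\beta=0$ and $m=0$, the invariants $N_6,N_9,\dots,N_{18}$ are \cite{ci2}
$$-\tfrac1{27},\quad\tfrac19,\quad-\tfrac{1093}{729},\quad\tfrac{119401}{2187},\quad-\tfrac{27428707}{6561}.$$
Modulo $7$ they are $1,4,6,3,1$, in agreement with $N_{k+6}\equiv-N_k$.
\end{rem}

\section{Asymptotics of oscillatory integrals}\label{sec:osc}

We prove Lemma \ref{lem:R}, working over $\overline{\Q(\lambda)}\ps\Lambda$.

Fix a maximal cone $\sigma$ and put $t_b=x_bw^b$ for $b\in\sigma$. By \eqref{eq:mori}, each $x^{\Psi(k)}w^k$ is a monomial in the $t_b$ times some $x^l$ with $l\in\Lambda$, and $f\equiv\sum_{b\in\sigma}t_b$ modulo $\fm$. So modulo $\fm$ the function $f-\sum_j\lambda_j\log w_j$ has non-degenerate critical points at $t_b=D_b|_\sigma$. They lift by Hensel's lemma. As $\sigma$ varies we obtain $|G|$ critical points $\alpha$, which is all of them. By Theorem \ref{thm:mirror} they index the idempotents, and
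$$\mu_{b\alpha}=x_bw^b(\alpha),\qquad(\tilde\epsilon_\alpha,\xi(g))=\Delta(\alpha)^{-1/2}g(\alpha).$$

Let $u_\alpha$ be the critical value. Up to a constant multiple of $z^{n/2}$, the formal expansion at $\alpha$ of
$$\int e^{(f-\sum_j\lambda_j\log w_j)/z}\,g\,\frac{dw}w$$
is $e^{u_\alpha/z}\Delta(\alpha)^{-1/2}\mathsf A(g)(\alpha)$. Integration by parts shows that it is $\Q[\lambda]$-linear in $g\in\mathcal B$. So we can define a vector $y_\alpha$, a power series in $z$ and in $x^l$ for $l\in\Lambda$, by
$$(y_\alpha,\Theta(g))=\Delta(\alpha)^{-1/2}\mathsf A(g)(\alpha).$$
Since $R(z)^*=R(-z)^{-1}$, the lemma says that $y_\alpha=R\tilde\epsilon_\alpha$.

Applying $z\theta_b$ to the integral replaces $g$ by $\nabla_bg$, and $\theta_bu_\alpha=\mu_{b\alpha}$. By Theorem \ref{thm:mirror}, $y_\alpha$ satisfies \eqref{eq:flat}.

Next we compare the two vectors modulo $\fm$. There \eqref{eq:flat} says that $D_b$ acts on both by $D_b|_\sigma$. The classes $\phi_v\equiv\Theta(w^v)$ of the sectors generate $\sH$ under the $\lambda_j$ and the $D_b$ with $b\in A^\circ$. So it is enough to compare pairings with the $\phi_v$. Modulo $\fm$ the integral of $w^v$ is a product over $b\in\sigma$ of integrals
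$$\int e^{(t-D\log t)/z}\,t^a\,\frac{dt}t=(-z)^{a-D/z}\,\Gamma(a-D/z),\qquad D=D_b|_\sigma,\quad a=\Psi_b(v).$$
Stirling's series gives
$$\mathsf A(w^v)(\alpha)\equiv w^v(\alpha)\exp\Bigl(-\sum_{b\in\sigma}\sum_{j\geq1}\frac{B_{j+1}(\Psi_b(v))}{j(j+1)}\Bigl(\frac z{D_b|_\sigma}\Bigr)^j\Bigr).$$
By \eqref{eq:qrr}, the exponential is the entry of $R(-z)^{-1}$ at $(\sigma,v)$. Hence $y_\alpha\equiv R\tilde\epsilon_\alpha$ modulo $\fm$.

Suppose that the difference is non-zero. Take a term $x^ly_l$ of it which is lowest for a positive grading of $\Lambda$, and choose $b$ with $l_b\neq0$. Then \eqref{eq:flat} gives $(zl_b+D_b|_\sigma-D_b)\,y_l=0$. The determinant of this operator is a non-zero polynomial in $z$, so $y_l=0$. This contradiction proves the lemma. \qed

\appendix
\section{A $p$-adic analysis of the $I$-function}\label{app}

We prove Proposition \ref{prop:padic}. Fix a prime $p$. Call $\cZ$ \emph{good} if $|\langle pv\rangle|=|v|$ for all its sectors $v$. Thus $Y$ is always good, and $\cX$ is good exactly when $\age(h^p)=\age(h)$ on $G$. We shall write $U^\cZ$, for good $\cZ$, as a limit which does not involve $\cZ$.

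Here $m,k\in P$ index rows and columns. We put $u_b=x_bw^b$ and $\sD=\diag(x^{\Psi(k)})$, and $\varphi$ is the substitution $x_b\mapsto x_b^p$.

\subsection{A recursion}
Let $\AH(y)=\exp(\sum_{j\geq0}y^{p^j}/p^j)\in\Z_p\ps y$ be the Artin--Hasse series, and let $n_j=(p^j-1)/(p-1)$. By Hensel's lemma there is $c\in p\Z_p^\times$ with $\sum_{i\geq0}c^{n_i}/p^i=0$. Put
$$c_j=c^{-n_j}\sum_{i\leq j}\frac{c^{n_i}}{p^i}=-c^{-n_j}\sum_{i>j}\frac{c^{n_i}}{p^i},\qquad\Phi(y)=\exp\Bigl(\sum_{j\geq0}c_jy^{p^j}\Bigr).$$
Then $c_0=1$ and $\operatorname{ord}_pc_j\geq p^j-j-1\geq0$. Also $c_j=c^{-p^{j-1}}c_{j-1}+p^{-j}$, which means that
\begin{equation}\label{eq:split}
\Phi(y)=\AH(y)\,\Phi(y^p/c).
\end{equation}

Let $\mathsf e_k$, $\hat{\mathsf e}_k$ and $\mathsf t_k$ be the coefficients of $w^k$ in $e^f$, $\prod_b\Phi(u_b)$ and $\prod_b\AH(u_b)$. They are polynomials in $x$, and vanish for $k\notin P$. Define matrices
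$$L_s=(\mathsf e_{p^sm-k}),\qquad\hat L_s=(\hat{\mathsf e}_{p^sm-k}),\qquad T=(\mathsf t_{pm-k}),\qquad\sC=\diag(c^{|k|}).$$
Each row has finitely many non-zero entries. By \eqref{eq:split},
$$\hat{\mathsf e}_{pm-k}=\sum_{m'\in P}c^{|m'|-|m|}\,\hat{\mathsf e}^{\,\varphi}_{m-m'}\,\mathsf t_{pm'-k},$$
and therefore
\begin{equation}\label{eq:rec}
\hat L_{s+1}=\sC^{-p^s}\,\hat L_s^\varphi\,\sC\,T .
\end{equation}

To pass from $\hat L_s$ to $L_s$, consider $W_j=\Phi^{(j)}(f)/\prod_b\Phi(u_b)$, where $\Phi^{(j)}$ is the $j$-th derivative. We claim that $W_j\in1+p\Z_p\ps u$. First, $\Phi'/\Phi\in1+p\Z_p\ps y$, and by induction the same holds for $\Phi^{(j)}/\Phi$. Second,
$$\Phi(f)\Big/\prod_b\Phi(u_b)=\exp\sum_{j\geq1}c_j\Bigl(f^{p^j}-\sum_bu_b^{p^j}\Bigr).$$
The exponent is divisible by $p$ and has no constant term, and $p^i/i!\in p\Z_p$ for $i\geq1$. This proves the claim, also for $p=2$.

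Let $W$ be the lower triangular matrix whose $k$-th column is $W_{|k|}w^k$. Then $W\equiv1\bmod p$. Since $f$ is homogeneous of degree one, the coefficient of $w^{m-k}$ in $\Phi^{(|k|)}(f)$ is $\Phi^{(|m|)}(0)\,\mathsf e_{m-k}$. Hence
\begin{equation}\label{eq:untwist}
\hat L_sW=\diag\bigl(\Phi^{(p^s|m|)}(0)\bigr)\,L_s,
\end{equation}
and the diagonal entries here are units.

\subsection{Hasse minors}

\begin{lem}\label{lem:hasse}
The matrices $\sD^{-p}T\sD$ and $\sD^{-1}W\sD$ have entries in $\Z_p[\Lambda]$. If $\cZ$ is good, the leading block minors of $\sD^{-p}T\sD$ are units in $\Z_p\ps\Lambda$.
\end{lem}

\begin{proof}
The $(m,k)$ entry of $\sD^{-p}T\sD$ involves the monomials $x^{j+\Psi(k)-\Psi(pm)}$, where $j\in\N^A$ and $\sum j_b\,b=pm-k$. So the first claim follows from \eqref{eq:mori}, and likewise for $W$. The constant term comes from $j+\Psi(k)=\Psi(pm)$. Modulo $p$ it is the following operator on the ring $\bigoplus_k\F_p\phi_k$:
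$$T_0(g)=\psi\Bigl(g\prod_b\AH(D_b)\Bigr),\qquad\psi(\phi_{pm})=\phi_m,\quad\psi(\phi_k)=0\ \text{ for }k\notin pP.$$

Let $\vartheta_b$ be the derivation $\phi_k\mapsto\Psi_b(k)\phi_k$. It is defined modulo $p$ because $\cZ$ is good. We have $\psi\vartheta_b=0$ and $\psi(D_b^pg)=D_b\psi(g)$. Also $\vartheta_b\AH(D_b)=\AH(D_b)\sum_{j\geq0}D_b^{p^j}$. Therefore
\begin{equation}\label{eq:comm}
T_0\circ(\vartheta_b+D_b)=-\Bigl(\sum_{j\geq0}D_b^{p^j}\Bigr)\,T_0 .
\end{equation}
For a sector $v$, let $v'$ be the unique sector with $\langle pv'\rangle=v$. The series $\AH(y)$ agrees with $e^y$ below degree $p$, so
\begin{equation}\label{eq:sector}
T_0\phi_v=\prod_b\frac1{\lfloor p\Psi_b(v')\rfloor!}\ \phi_{v'}+\text{terms of higher degree}.
\end{equation}

Given $k$, put $v=\langle k\rangle$, $r_b=\lfloor\Psi_b(k)\rfloor$ and $g_k=\prod_b(\vartheta_b+D_b)^{r_b}\phi_v$. Then $g_k$ is $\phi_k$ plus terms of lower degree. By \eqref{eq:comm} and \eqref{eq:sector}, $T_0g_k$ is a non-zero multiple of $\phi_{k'}$ plus terms of higher degree, where $k'=v'+\sum r_b\,b$. Since $\cZ$ is good, $k\mapsto k'$ is a degree-preserving bijection of $P$. So every leading block of $T_0$ is invertible.
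\end{proof}

\subsection{Convergence}
By Lemma \ref{lem:hasse} for $Y$, the leading block minors of $T$ are non-zero modulo $p$. Invert them in $\Z_p[x^{\pm1}]$ and complete $p$-adically to get a ring $\mathcal R$. The map $\varphi$ extends to $\mathcal R$. For good $\cZ$, Lemma \ref{lem:hasse} gives an expansion map $\iota_\cZ$ from $\mathcal R$ to the $p$-adic completion of $\Z_p\ps\Lambda[x^{\pm1}]$, which commutes with $\varphi$.

\begin{lem}\label{lem:conv}
There are block upper unitriangular matrices $U_s$ over $\mathcal R$, $s\geq1$, with the following properties.
\begin{enumerate}
\item $L_sU_s^{-1}$ is block lower triangular.
\item $U_{s+1}\equiv U_s\bmod p^s$ and $U_1\equiv[T]_+\bmod p$.
\item For good $\cZ$, the matrix $\sD^{-1}\iota_\cZ(U_s)\sD$ has entries in $\Z_p\ps\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Define
$$\hat U_0=1,\qquad Z_s=\sC^{-1}\hat U_s^\varphi\,\sC\,T,\qquad\hat U_{s+1}=[Z_s]_+,\qquad U_s=[\hat U_sW]_+ .$$
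Conjugation by $\sC$ multiplies each entry above the diagonal blocks by a positive power of $c$. So $Z_s\equiv T\bmod p$, and the Gauss decompositions exist over $\mathcal R$. For the same reason, $\hat U_s\equiv\hat U_{s-1}\bmod p^{s-1}$ implies $Z_s\equiv Z_{s-1}\bmod p^s$. This proves (2) by induction.

The matrix $\hat L_0$ is lower triangular. By \eqref{eq:rec} and induction, $\hat L_s\hat U_s^{-1}$ is block lower triangular. Then (1) follows from \eqref{eq:untwist}. Finally, (3) follows by induction from Lemma \ref{lem:hasse} and the identity
\[\sD^{-p}Z_s\sD=\sC^{-1}(\sD^{-1}\hat U_s\sD)^\varphi\,\sC\cdot\sD^{-p}T\sD.\qedhere\]
\end{proof}

Let $U_\infty=\lim U_s$, a matrix over $\mathcal R$.

\subsection{Identification of the limit}

\begin{lem}\label{lem:ident}
If $\cZ$ is good, then $\iota_\cZ(U_\infty)=U^\cZ$.
\end{lem}

\begin{proof}
Set $z=1$. For $m\in P$, let $\mathrm{ev}_m$ take the component in the sector $\langle m\rangle$ and substitute $D_b=\Psi_b(m)$. Equivalently, restrict to $(\sigma,\langle m\rangle)$ for a maximal cone $\sigma$ containing $m$, and put $\lambda=m$. The coefficients of \eqref{eq:I} are rational functions with denominators $D_b+a$, $a>0$, so $\mathrm{ev}_m$ is defined on them. Formula \eqref{eq:gamma} becomes
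\begin{equation}\label{eq:ev}
x^{\Psi(m)}\,\mathrm{ev}_m\sI(w^k)=\Bigl(\prod_b\lfloor\Psi_b(m)\rfloor!\Bigr)\,\mathsf e_{m-k}.
\end{equation}

Let $t=p^s$, where $s\to\infty$ through values for which $\langle tm\rangle=\langle m\rangle$ for all $m$. The classes $\nu_k(t)$ of \eqref{eq:nu} form a basis of $\sH$ for Newton interpolation. Indeed, $\mathrm{ev}_{tm}\nu_k(t)$ is non-zero exactly when $\Psi(m)-\Psi(k)\in\N^A$. So the matrix $\mathsf N_t=(\mathrm{ev}_{tm}\nu_k(t))$ is lower triangular and invertible. It preserves sectors, and
$$\mathsf N_t=\mathsf N_1\diag\bigl(t^{|k|-|\langle k\rangle|}\bigr).$$
Put $\sI_s=\mathsf N_t^{-1}\cdot(\mathrm{ev}_{tm}\sI(w^k))_{m,k}$.

We claim that each coefficient of each entry of $\sI_s$ tends $p$-adically to the corresponding coefficient of $\sI$. Consider a coefficient $g$ of \eqref{eq:I}, lying in the sector $v$, and the rows of degree at most $d$, where $d\geq|v|$. Write $g=g_{\leq d}+g_{>d}$, where $g_{\leq d}$ is the Taylor polynomial of cohomological degree at most $d$. The first summand contributes its coordinates in the basis $\nu_k(t)$. These tend to its coordinates in the basis $\nu_k(0)=\phi_k$. The values $\mathrm{ev}_{tm}g_{>d}$ are $O(t^{d+1-|v|})$, while the relevant entries of $\mathsf N_t^{-1}$ are $O(t^{|v|-d})$. So the second summand contributes $O(t)$. This proves the claim.

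The matrices $\sI_s\sD$ and $\sI\sD$ have entries in $\Q\ps\Lambda$. Their constant terms express the $\nu_k(1)$ in the bases $\nu_k(t)$ and $\phi_k$, so they are block upper unitriangular. Hence the Gauss decompositions exist, and each coefficient of a factor is a polynomial in finitely many coefficients of the matrix. It follows that $[\sI_s]_+\to U^\cZ$ coefficient by coefficient.

By \eqref{eq:ev}, $\sI_s$ is a lower triangular matrix times $L_s$. So parts (1) and (3) of Lemma \ref{lem:conv} give $[\sI_s]_+=\iota_\cZ(U_s)$. By part (2), these matrices converge to $\iota_\cZ(U_\infty)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:padic}]
Since $Y$ is good, Lemma \ref{lem:ident} shows that $U^Y$ is $p$-integral. Modulo $p^s$, an element of $\mathcal R$ is a Laurent polynomial divided by a product of minors of $T$. So if $\cX$ is good, the same lemma gives $U^Y_{mk}\sim_pU^\cX_{mk}$.

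Conversely, suppose that $U^Y_{mk}\sim_pU^\cX_{mk}$ for all $m,k$. By Lemma \ref{lem:conv}(2), $T(U^Y)^{-1}$ is block lower triangular modulo $p$. By \eqref{eq:isom}, $U^\cX$ is $p$-integral and $T(U^\cX)^{-1}$ is block lower triangular modulo $p$.

Set $x=0$. The columns of $U^\cX$ become the classes $\nu_k(1)$. For a sector $v$ we have $\nu_{v+e_j}(1)=\phi_{v+e_j}-v_j\phi_v$. So all the $v_j$ are $p$-integral, and $p\nmid|G|$. This is all that \eqref{eq:sector} requires. Since $\nu_v(1)=\phi_v$, the $v$-th column of $T(U^\cX)^{-1}$ reduces to $T_0\phi_v$. By \eqref{eq:sector} it has a non-zero entry in row $v'$, so $|v'|\geq|v|$. As $v\mapsto v'$ is a permutation of a finite set, $|v'|=|v|$ for all $v$. Thus $\cX$ is good.
\end{proof}

\end{document}
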